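\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{\mathbb C}\newcommand\N{\mathbb N}\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}\newcommand\cO{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Tails of plane curve singularities]{A characterization of the curves occurring in tails of plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H20 (primary), 14H10, 14H55, 14G22, 32H02 (secondary)}

\begin{document}
\begin{abstract}
Stable reduction of a smoothing of a plane curve singularity replaces the singular point by a pointed stable curve, called the tail. We determine all the curves which occur as components of tails, for every genus and every number of attaching points. They are the iterated spectral covers of the affine line which have trivial canonical bundle. For components attached at a single point, the Weierstrass semigroups that occur are exactly the telescopic ones. We also determine the affine curves all of whose compact subsets embed in $\C^2$ by maps of bounded degree.
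\end{abstract}
\maketitle

\section{Introduction}

Let $S=\{F(t,x,y)=0\}\subset(\C^3,0)$ be a smoothing of a plane curve singularity: the fibre over $t=0$ is reduced, and the nearby fibres are smooth. After a base change $t\mapsto t^m$ there is a normal surface $X$ and a proper map $X\to S$, an isomorphism away from the origin, such that the central fibre $X_0$ is reduced and nodal and its components over the origin are stable. This is the \emph{local stable reduction}. The curve lying over the origin is its \emph{tail}.

\begin{definition}
A \emph{piece} of the tail is an irreducible component of the tail from which the nodes of $X_0$ have been removed.
\end{definition}

A piece is a smooth affine curve, so it carries the same information as the normalized component with its marked points.

The problem of describing tails is a classical part of the study of stable limits (see \cite[Chapter 3]{HM} and the survey \cite{CM}). The closest earlier work is that of Hassett \cite{H}, who constructs families of tails for the singularities of toric and quasitoric type. It builds on Pinkham's description of deformations of negative weight \cite{P}. These results produce tails of particular singularities. They do not say which curves can appear when the singularity and its smoothing are arbitrary, and we know of no earlier answer to that question.

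The main result of this paper, Theorem \ref{thm:main}, answers it. A curve is a piece of a tail if and only if its canonical bundle is trivial and it is a \emph{spectral tower}, that is, it is reached from the affine line by repeatedly choosing a curve in the cotangent bundle of the previous one. The theorem concerns individual pieces. It does not describe how they fit together in the tails of a given singularity.

The first ingredient of the proof is the theory of approximate roots of Abhyankar and Moh \cite{AM}. It shows that a limit of embedded discs covers a smooth branch (Section \ref{sec:discs}). The second is a rescaling of the plane transversally to a curve (Section \ref{sec:tubes}), a formal version of affine modification \cite{KZ}. Each rescaling adds one floor to the tower, and the process stops because the contact between two suitable arcs drops each time. This gives Proposition \ref{prop:formal}, from which the theorem is deduced in Section \ref{sec:main}.

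Section \ref{sec:one} treats pieces with one puncture. In Section \ref{sec:degree} we use the same proposition to settle the bounded degree case of the embedding problem for punctured Riemann surfaces in $\C^2$.

\section{Spectral towers}

From now on a \emph{curve} is a smooth connected affine algebraic curve $C=R\smallsetminus\{p_1,\dots,p_n\}$, where $R$ is compact of genus $g$ and $n\ge1$. It is \emph{hyperbolic} if $2g-2+n>0$. Pieces of tails are hyperbolic. We write $\cO(U)$ for the ring of regular functions on $U$, and all line bundles are algebraic.

An \emph{immersion} is a morphism whose differential is everywhere injective. The image of an injective immersion may be singular, since a branch coming from a puncture may pass through it.

\begin{definition}
A curve $C$ is a \emph{spectral tower} if there are nonconstant morphisms of curves
$$C=C_r\to C_{r-1}\to\dots\to C_0=\A^1,\qquad r\ge1,$$
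such that each $C_i\to C_{i-1}$ lifts to an injective immersion $C_i\to T^*C_{i-1}$.
\end{definition}

The name refers to the spectral curves of \cite{BNR}, although our maps need not be finite.

\begin{definition}[cf.\ \cite{KP}]
The \emph{telescopic} semigroups are those obtained from $\N$ by finitely many steps $H\mapsto mH+\N\beta$, where $m\ge2$, $\beta\in H$ and $\gcd(m,\beta)=1$.
\end{definition}

\section{Statement of the theorems}

\begin{theorem}\label{thm:main}
A hyperbolic curve $C$ is a piece of a tail of a plane curve singularity if and only if the following conditions hold:
\begin{enumerate}
\item the canonical bundle of $C$ is trivial;
\item $C$ is a spectral tower.
\end{enumerate}
In that case, for every sufficiently large $d$, it occurs in a smoothing of $x^d+y^d=0$ by smooth projective plane curves of degree $d$.
\end{theorem}

\begin{remark}
Suppose $g\ge2$ and $R$ has no map of degree at least $2$ onto a curve of positive genus. Then (2) just says that $C$ has an injective immersion into $\A^2$. Indeed, $C$ is open in the first $C_i$ of positive genus, and $T^*C_{i-1}$ is open in $\A^2$.
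\end{remark}

\begin{theorem}\label{thm:one}
A curve $C=R\smallsetminus\{p\}$ of genus $g\ge1$ is a piece of a tail if and only if there are rings
$$\C[x]=A_0\subset A_1\subset\dots\subset A_r=\cO(C),\qquad A_i=A_{i-1}[Y]/(F_i),$$
with each $F_i$ monic and each $A_i$ smooth. A numerical semigroup other than $\N$ is the Weierstrass semigroup of such a pair $(R,p)$ if and only if it is telescopic.
\end{theorem}

The semigroups of plane branches and those of plane curves with one place at infinity are telescopic, and their generators satisfy further inequalities, in opposite directions (see \cite{PP}). By Theorem \ref{thm:one}, there is no such restriction for pieces of tails.

\section{The arc criterion}

Set $\Lambda=\bigcup_m\C[[t^{1/m}]]$. Let $U$ and $V$ be smooth affine varieties. An \emph{arc} on $U$ is a $\Lambda$-point of $U$, and its \emph{centre} is its value at $t=0$. A \emph{formal map} $\Phi\colon U\rightsquigarrow V$ is a $\C$-algebra homomorphism $\Phi^*\colon\cO(V)\to\cO(U)[[t]]$. Formal maps can be composed, and they send arcs to arcs. A bar denotes reduction modulo $t$, so $\bar\Phi\colon U\to V$ is a morphism.

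\begin{definition}
A formal map is \emph{separating} if it is injective on arcs and its differential along every arc is injective.
\end{definition}

The arcs are the geometric points of the affinoid space over $\C((t))$ with algebra $\cO(U)[[t]][1/t]$. A separating map is thus an injective immersion of affinoid spaces. We refer to \cite{BGR} for these spaces.

\begin{proposition}\label{prop:formal}
A curve $C$ has a separating formal map to $\A^2$ if and only if it is a spectral tower.
\end{proposition}

The proof is in Section \ref{sec:formal}. We first translate the definition into algebra. Let $A=\cO(C)$ and $\Phi=(x,y)$ with $x,y\in A[[t]]$. In the ring $(A\otimes A)[[t]]$, let $I$ be the ideal of the diagonal, and let $I_\Phi\subset I$ be generated by $x\otimes1-1\otimes x$ and $y\otimes1-1\otimes y$.

\begin{lemma}\label{lem:stable}
The map $\Phi$ is separating if and only if $t^N$ annihilates $I/I_\Phi$ for some $N$. In that case every $\Phi'\equiv\Phi\pmod{t^{N+1}}$ is separating.
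\end{lemma}

\begin{proof}
The support of $(I/I_\Phi)[1/t]$ consists of the pairs of distinct arcs with the same image and the pairs $(\alpha,\alpha)$ such that $d\Phi$ vanishes along $\alpha$. This proves the first statement. The generators of $I_{\Phi'}$ differ from those of $I_\Phi$ by elements of $t^{N+1}I\subset tI_\Phi$. Hence $I_{\Phi'}=I_\Phi$ by Nakayama's lemma.
\end{proof}

\section{Approximate roots}

Let $L=\C((\xi))((t))$. For $h\in L^*$, let $o(h)$ be the $\xi$-order of its first nonzero $t$-coefficient. Then $v(h)=(\ord_th,o(h))$ is a valuation with values in $\Z^2$, ordered lexicographically. The group $G$ of $a$-th roots of unity acts on $L$ by $\xi\mapsto\zeta\xi$. We write $h_\zeta$ for the image of $h$. Its leading term is $\zeta^{o(h)}$ times that of $h$.

The next lemma is the theorem of Abhyankar and Moh \cite{AM} for this valuation. Versions for valuations of higher rank go back to Sathaye \cite{S}. We include a proof of the form we need.

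\begin{lemma}\label{lem:AM}
Let $P\subset L^G$ be a $\C$-subalgebra. Let $y\in L$ have $a$ distinct conjugates, and assume that $F=\prod_{\zeta\in G}(Y-y_\zeta)$ lies in $P[Y]$. Then there are integers $a=e_0>\dots>e_r=1$ and elements $g_1,\dots,g_r\in P[y]$ with the following properties, where $n_i=e_{i-1}/e_i$:
\begin{enumerate}
\item $g_1=y-\frac1a\sum_\zeta y_\zeta$, and $\gcd(e_{i-1},o(g_i))=e_i$ for all $i$;
\item the monomials $g^k=g_1^{k_1}\cdots g_r^{k_r}$ with $0\le k_i<n_i$ form a $P$-basis of $P[y]$, and the integers $o(g^k)$ are distinct modulo $a$;
\item $n_io(g_i)\in o(P\smallsetminus\{0\})+\sum_{j<i}\N\,o(g_j)$.
\end{enumerate}
In particular, a nonzero sum $\sum c_kg^k$ with $c_k\in P$ has the same value of $o$ as one of its terms.
\end{lemma}

\begin{proof}
The sets $\{\zeta: v(y_\zeta-y)\ge\rho\}$ are subgroups of $G$. List them as $G=G_0\supsetneq\dots\supsetneq G_r=1$ and set $e_i=|G_i|$. On $G_{i-1}\smallsetminus G_i$ the value $v(y_\zeta-y)$ is a constant $\rho_i$, and $\rho_1<\dots<\rho_r$. Let $Q_i\in P[Y]$ be the polynomial part of the monic root $F^{1/e_{i-1}}\in P((1/Y))$. It has degree $a/e_{i-1}$. Set $g_i=Q_i(y)$.

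Fix $i$. Let $\eta$ be the average of $y$ over $G_{i-1}$ and let $\epsilon=y-\eta$. Then $v(\epsilon)\ge\rho_i$, and $\epsilon_\zeta-\epsilon=y_\zeta-y$ for $\zeta\in G_{i-1}$. Hence $v(\epsilon)=\rho_i$, and an element $\zeta\in G_{i-1}$ lies in $G_i$ exactly when $\zeta^{o(\epsilon)}=1$. Thus $\gcd(e_{i-1},o(\epsilon))=e_i$.

Set $\psi=\prod_{\zeta\in G/G_{i-1}}(Y-\eta_\zeta)$. The element $\psi'(\eta)$ is fixed by $G_{i-1}$, so (1) will follow from
\begin{equation}\label{eq:root}
v(g_i)=v(\psi'(\eta)\,\epsilon).
\end{equation}
For $i=1$ we have $g_1=\epsilon$ and $\psi'=1$. Let $i>1$, and write $\rho=\rho_{i-1}$ and $\delta=v(\psi'(\eta))$. The difference of two roots of $\psi$ has value at most $\rho$. Therefore $v(\psi(y))=\delta+\rho_i$.

We claim that if each of $z_0,\dots,z_k$ is either $y$ or a root of $\psi$, then the divided difference satisfies
\begin{equation}\label{eq:dd}
v(\psi[z_0,\dots,z_k])\ge\delta-(k-1)\rho .
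\end{equation}
This holds for $k=0$. If $v(z_j-z_l)\le\rho$ for some $j,l$, it follows by induction from the recursion for divided differences. Otherwise there is a root $\eta'$ with $v(z_j-\eta')>\rho$ for all $j$. The coefficient of $(Y-\eta')^m$ in $\psi$ has value at least $\delta-(m-1)\rho$. The divided difference of $(Y-\eta')^m$ is zero or a form of degree $m-k$ in the $z_j-\eta'$. This proves \eqref{eq:dd}.

Now expand
$$F^{1/e_{i-1}}=\psi\prod_{\zeta\in G}\Bigl(1-\frac{\epsilon_\zeta}{Y-\eta_\zeta}\Bigr)^{1/e_{i-1}}$$
by total degree $k$ in the $\epsilon_\zeta$. Only finitely many terms have a polynomial part. The term with $k=0$ is $\psi$. The terms with $k=1$ cancel, since the $\epsilon_\zeta$ sum to zero on each coset of $G_{i-1}$. The polynomial part of $\psi/\prod_{j=1}^k(Y-z_j)$ is $\psi[Y,z_1,\dots,z_k]$. So by \eqref{eq:dd}, a term with $k\ge2$ contributes to $g_i$ an element of value at least
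$$k\rho_i+\delta-(k-1)\rho>\delta+\rho_i.$$
This proves \eqref{eq:root} and (1).

The polynomials $Q_1^{k_1}\cdots Q_r^{k_r}$ with $k_i<n_i$ are monic, and there is one of each degree less than $a$. Together with (1), this gives (2). The last sentence of the lemma follows, since $o(P\smallsetminus\{0\})\subset a\Z$.

For (3), set $Q_{r+1}=F$ and $g_{r+1}=0$. Comparing degrees gives
$$g_{i+1}=g_i^{n_i}+\sum c_k\,g_1^{k_1}\cdots g_i^{k_i},\qquad c_k\in P,\quad k_j<n_j.$$
All terms on the right have $o\in e_i\Z$, while $g_{i+1}$ is zero or has $o\notin e_i\Z$. The terms of the sum have distinct values, so one of them has the same value as $g_i^{n_i}$. For this term $k_io(g_i)\in e_{i-1}\Z$, and so $k_i=0$.
\end{proof}

\section{Limits of embedded discs}\label{sec:discs}

Let $\Phi\colon C\rightsquigarrow U$ be a separating map from a curve to a smooth affine surface, with $\bar\Phi$ nonconstant. For $c\in C$, let $\Gamma_c$ be the reduced image of the germ $(C,c)$ under $\bar\Phi$. It is a single branch, which $(C,c)$ may cover several times.

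\begin{lemma}\label{lem:one}
The branch $\Gamma_c$ is smooth.
\end{lemma}

\begin{proof}
In formal coordinates, $\Phi$ is given near $c$ by two elements $x,y$ of the maximal ideal of $D=\C[[s,t]]$. Assume that $\Gamma_c$ is singular. After subtracting a polynomial in $x$ from $y$, we may suppose that $a=\ord_s\bar x$ and $b=\ord_s\bar y$ satisfy $a<b<\infty$ and $a\nmid b$.

The ring $D$ is free of rank $a$ over $P=\C[[x,t]]$. The points of a geometric fibre of $D[1/t]$ over $P[1/t]$ are arcs centred at $c$. As $\Phi$ is separating, $y$ takes distinct values at these points and has nonzero derivative at the multiple ones. So $y$ generates each closed fibre, and
\begin{equation}\label{eq:mono}
P[y][1/t]=D[1/t].
\end{equation}

Choose a root $\xi=x^{1/a}\in\C((s))[[t]]$. Its reduction is a uniformizer, so Taylor expansion identifies $\C((s))((t))$ with $L$. Under this identification $P\subset L^G$, $o(s)=1$, and $o\ge0$ on $D\smallsetminus\{0\}$. By \eqref{eq:mono}, an element of $G$ which fixes $y$ also fixes $s$, and is therefore trivial. Hence the $y_\zeta$ are the roots of the characteristic polynomial of $y$ over $P$, and Lemma \ref{lem:AM} applies. Since $a\nmid b$, we have $o(g_1)=b$.

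By \eqref{eq:mono}, $t^Ns^{b-a}\in P[y]$ for some $N$. Thus $b-a=o(c_kg^k)$ for some $k$ and some $c_k\in P$. Reducing modulo $a$ gives $g^k=g_1$. Then $o(c_k)=-a<0$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:two}
If $\bar\Phi(c)=\bar\Phi(c')$, then $\Gamma_c=\Gamma_{c'}$.
\end{lemma}

\begin{proof}
Let $s,s'$ be coordinates at $c,c'$. Let $B$ be the quotient of $\C[[s,s',t]]$ by the two equations $\Phi(s,t)=\Phi(s',t)$. It has dimension at least $1$. If the branches are distinct, then $B/tB$ has dimension $0$. Normalizing a component of $B$ then gives a $\C[[t]]$-homomorphism $B\to\Lambda$. This is a pair of arcs with the same image and with distinct centres $c,c'$, a contradiction.
\end{proof}

\section{Tubes around a curve}\label{sec:tubes}

\begin{lemma}\label{lem:tube}
Let $\nu\colon C'\to U$ be an injective immersion of a curve in a smooth affine surface. Let $\mathrm{pr}\colon N\to C'$ be its normal bundle. There is a separating formal map $\Psi\colon N\rightsquigarrow U$ with $\bar\Psi=\nu\circ\mathrm{pr}$ such that:
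\begin{enumerate}
\item if $s$ is a coordinate at $c\in C'$ and $z$ is a linear fibre coordinate on $N$ near $c$, then $\Psi(s,z)=(s,tz)$ in suitable formal coordinates on $U$ at $\nu(c)$;
\item if $\Phi\colon C\rightsquigarrow U$ has reduction $\nu\circ\pi$ for a morphism $\pi\colon C\to C'$, then $\Phi=\Psi\circ\Phi'$ for some $\Phi'\colon C\rightsquigarrow N$ with $\mathrm{pr}\circ\bar\Phi'=\pi$.
\end{enumerate}
If $\Phi$ is separating, so is $\Phi'$.
\end{lemma}

\begin{proof}
Write $\cO(N)=\bigoplus_kN_k$, graded by degree along the fibres. Since $C'$ is affine, the map $\nu^*TU\to N$ splits. A splitting extends $\nu$ to the first order neighbourhood of the zero section. Since $U$ is smooth, this extends further to a homomorphism $\theta\colon\cO(U)\to\prod_kN_k$. The differential of $\theta$ is invertible along the zero section, so $\theta$ identifies $\widehat\cO_{U,\nu(c)}$ with $\C[[s,z]]$.

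Define $\Psi^*$ by applying $\theta$ and then multiplying $N_k$ by $t^k$. Then (1) holds. Two arcs with the same image under $\Psi$ are centred over the same point of $C'$, because $\nu$ is injective. Hence (1) shows that $\Psi$ is separating.

For (2), we construct $\lambda\colon\cO(N)\to\cO(C)[[t]]$ whose reduction is $\pi$ followed by the zero section, and whose continuous extension to $\prod N_k$ satisfies $\lambda\circ\theta=\Phi^*$. Suppose that $\lambda$ is known modulo $t^m$. It lifts modulo $t^{m+1}$ since $N$ is smooth. The error is $t^m$ times a section of $\pi^*\nu^*TU$, and it can be corrected because $d\theta$ is invertible. Now $\lambda(N_k)$ is divisible by $t^k$, and we set $\Phi'^*=t^{-k}\lambda$ on $N_k$. The last statement follows from $\Phi=\Psi\circ\Phi'$.
\end{proof}

If $U$ is the cotangent bundle of a curve, it has a nowhere vanishing $2$-form. In that case $N\cong T^*C'$.

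\section{Proof of Proposition \ref{prop:formal}}\label{sec:formal}

Let $C$ be a spectral tower. The injective immersion $C_r\to T^*C_{r-1}$ is separating. Composing it with the maps $T^*C_i\rightsquigarrow T^*C_{i-1}$ of Lemma \ref{lem:tube} gives a separating map to $T^*C_0=\A^2$.

Conversely, let $(x,y)$ be separating. Then $x$ and $y$ are not both in $\C[[t]]$. After subtracting elements of $\C[[t]]$, dividing by a power of $t$ and possibly exchanging $x$ and $y$, we may assume that $\bar x$ is nonconstant. This gives a separating map $\Phi_0\colon C\rightsquigarrow T^*C_0$ with $C_0=\A^1$.

Suppose that we have a separating map $\Phi_i\colon C\rightsquigarrow T^*C_i$ such that $\pi_i=\mathrm{pr}\circ\bar\Phi_i$ is nonconstant. Normalize the closure of $\bar\Phi_i(C)$, and let $C_{i+1}$ be the image of $C$ in this normalization. We obtain a factorization
$$\bar\Phi_i\colon C\xrightarrow{\ \pi_{i+1}\ }C_{i+1}\xrightarrow{\ \nu_{i+1}\ }T^*C_i$$
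with $\pi_{i+1}$ surjective. The map $\nu_{i+1}$ is an immersion by Lemma \ref{lem:one}, and it is injective by Lemma \ref{lem:two}. Lemma \ref{lem:tube} gives $\Phi_i=\Psi_{i+1}\circ\Phi_{i+1}$, where $\Phi_{i+1}\colon C\rightsquigarrow T^*C_{i+1}$ is separating and lies over $\pi_{i+1}$.

If some $\pi_r$ with $r\ge1$ has degree $1$, it is an isomorphism and $C$ is a spectral tower. Assume that this never happens. The degrees of the $\pi_i$ do not increase, so from some index $j\ge1$ on they are constant and at least $2$. The curves $C_i$ with $i\ge j$ are then all identified with $C_j$, and $\nu_{i+1}$ is a section of $T^*C_i$.

We reach a contradiction by following the contact of two arcs with a common projection. Such pairs are called vertically aligned in \cite{NPP}. Choose distinct unramified points $a,b\in C$ over a point $c\in C_j$. Choose $u\in\cO(C_j)$ with a simple zero at $c$, and regard it as a function on $T^*C_j$. By Hensel's lemma there are arcs $\alpha,\beta$ over $\C[[t]]$, centred at $a,b$, on which $\Phi_j^*u$ vanishes. For $i\ge j$, the arcs $\alpha_i=\Phi_i(\alpha)$ and $\beta_i=\Phi_i(\beta)$ are distinct and have the same centre $\nu_{i+1}(c)$. So their contact
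$$q_i=\min_{h\in\cO(T^*C_i)}\ord_t\bigl(h(\alpha_i)-h(\beta_i)\bigr)$$
is a positive integer. It can be computed using any formal coordinates at the centre.

Use the coordinates $(s,z)$ on $T^*C_i$ given by Lemma \ref{lem:tube}(1) for $\nu_{i+1}$. Let $u_i$ be the pull-back of $u$ by $\Psi_{j+1}\circ\dots\circ\Psi_i$. It vanishes on both $\alpha_i$ and $\beta_i$. Its reduction is $u\circ\mathrm{pr}$, and $\{z=0\}$ is the section $\nu_{i+1}$, so $\partial u_i/\partial s$ is a unit. Therefore $s(\alpha_i)-s(\beta_i)$ is a multiple of $z(\alpha_i)-z(\beta_i)$, and the latter has order $q_i$. Since $z/t$ is a fibre coordinate on $T^*C_{i+1}$, we get $q_{i+1}\le q_i-1$ for all $i\ge j$. This is impossible.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Set $A=\cO(C)$.

\begin{proof}[Proof of the ``only if'' direction]
Let $C$ be a piece. After a further base change and a resolution of the singularities of $X$, we may assume that $X$ is smooth, that $X_0$ is reduced with simple normal crossings, and that $C$ is a compact component $E$ of $X_0$ minus the nodes. We keep the notation $F$ for the equation after base change.

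The form $dx\wedge dt/F_y$ has no zeros or poles on $S\smallsetminus\{0\}$. Its pull-back $\Omega$ to $X$ is meromorphic, with divisor supported in $X_0$. Let $k$ be its order along $E$. The residue of $t^{-k-1}\Omega$ along $E$ is a rational form with no zeros or poles on $C$. This proves (1).

The compact one-dimensional spaces $mE$ are projective. Removing the nodes from $mE$ gives an affine scheme which is flat over $\C[t]/(t^m)$ and has special fibre $C$. Deformations of smooth affine schemes are trivial, so the limit of their coordinate rings is isomorphic to $A[[t]]$. The functions $x,y$ thus define a formal map $\Phi\colon C\rightsquigarrow\A^2$.

At a point of $C\times C$, the completion of $I/I_\Phi$ equals that of the analogous coherent analytic module on the fibre product of $X$ with itself over the $t$-line. That module is supported in $\{t=0\}$, since $(x,y)$ embeds the other fibres. So $I/I_\Phi$ is $t$-torsion. Lemma \ref{lem:stable} and Proposition \ref{prop:formal} now give (2).
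\end{proof}

\begin{proof}[Proof of the ``if'' direction]
Let $M$ be the affinoid curve with algebra $A[[t]][1/t]$. Its ring of power-bounded functions is $A[[t]]$. By a \emph{polynomial} we mean here an element of $\C[t^{\pm1},\mathsf x,\mathsf y]$.

\smallskip\noindent\textbf{Step 1.} \emph{We embed $M$ as a closed curve in a Weierstrass domain.}
By Proposition \ref{prop:formal} and Lemma \ref{lem:stable}, there is a separating pair $x,y\in A[t]$. Let $P(t,\mathsf x,\mathsf y)$ be the irreducible relation between $t$, $x$ and $y$. After exchanging $x$ and $y$ if necessary, we have $P_{\mathsf y}(t,x,y)=t^kw$ with $\bar w\ne0$. Choose $h\in A$ such that $\bar wh$ has a pole at every puncture. Replace $y$ by $y+t^Nh$, where $N>k$ is so large that the pair is still separating. The polynomial $u=t^{-N-k}P$ now restricts to an element of $A[[t]]$ with reduction $\bar wh$.

The ring $A$ is finite over $\C[\bar wh]$. Hence the map from $M$ to the Weierstrass domain
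$$W=\{|\mathsf x|\le1,\ |\mathsf y|\le1,\ |u|\le1\}$$
is finite. It is also an injective immersion, so it is a closed embedding.

\smallskip\noindent\textbf{Step 2.} \emph{We cut out $M$ by one equation.}
The conormal bundle of $M$ in $W$ is dual to the canonical bundle of $M$, so it is trivial by (1). Lift a generator to a function $f\in\cO(W)$ vanishing on $M$. The zero scheme of $f$ is a disjoint union $M\sqcup M'$. Polynomials are dense in $\cO(W)$, so there is a polynomial $u'$ with $|u'|<1$ on $M$ and $|u'|>1$ on $M'$. Replace $W$ by $W\cap\{|u'|\le1\}$. Then $M$ is the whole zero scheme of $f$, and
$$1=a_0f+a_1f_{\mathsf x}+a_2f_{\mathsf y}\qquad\text{with } a_0,a_1,a_2\in\cO(W).$$

Let $\epsilon\in\cO(W)$ be small. The substitution $(\mathsf x,\mathsf y)\mapsto(\mathsf x-\epsilon a_1,\mathsf y-\epsilon a_2)$ is an automorphism of $W$, and it turns $f+\epsilon$ into $(1+\epsilon a_0)f+O(\|\epsilon\|^2)$. Iterating, as in \cite{E}, we obtain an automorphism of $W$ close to the identity which identifies $\{f+\epsilon=0\}$ with $M$. It does not change the reduction of $u$.

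\smallskip\noindent\textbf{Step 3.} \emph{We construct the smoothing.}
Choose a polynomial $f_1$ close to $f$, and set $\mathsf x'=t\mathsf x$ and $\mathsf y'=t\mathsf y$. For large $l$ we have $t^lf_1=t\,f_2(t,\mathsf x',\mathsf y')$ with $f_2\in\C[t,\mathsf x',\mathsf y']$. For $d>\deg f_2$ set
$$F=\mathsf x'^{\,d}+\mathsf y'^{\,d}+t\,f_2(t,\mathsf x',\mathsf y')+\gamma t^d,\qquad\gamma\in\C.$$
All fibres of $S=\{F=0\}$ are transverse to the line at infinity. For general $\gamma$ the fibre over $t=1$ is smooth, and so all but finitely many fibres are smooth projective plane curves of degree $d$. Moreover
$$t^{-l}F=f_1+t^{d-l}(\mathsf x^d+\mathsf y^d+\gamma).$$
For all large $d$, Step 2 therefore lets us identify $M$ with $\{F=0\}\cap W$.

\smallskip\noindent\textbf{Step 4.} \emph{We find $C$ in the tail.}
By density, there are polynomials $b_1,\dots,b_m$, among them $\mathsf x,\mathsf y,u,u'$, whose restrictions to $M$ lie in $A[[t]]$ and whose reductions generate $A$. Let $B$ be the subalgebra of $\C[t^{\pm1},\mathsf x,\mathsf y]/(F)$ generated by $t$ and the $b_i$, and let $\widehat B$ be its $t$-adic completion. Then $\widehat B[1/t]$ is the algebra of $\{F=0,\ |b_i|\le1\}=M$. So $\widehat B$ is a subring of $A[[t]]$ which surjects onto $A$, and by completeness it equals $A[[t]]$. Thus $\operatorname{Spec}B$ is a birational model of $S$ with reduced central fibre $C$. This fibre maps to the origin, because $\mathsf x',\mathsf y'\in tB$.

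Complete $\operatorname{Spec}B$ to a model which is proper over the germ $S$, and apply semistable reduction. This does not alter the smooth points of the central fibre. We get a smooth surface with reduced normal crossing fibre, in which $C$ is open in a component $E$ and contains no node. The local stable reduction is obtained by contracting $(-1)$-curves, and then chains of $(-2)$-curves, over the origin.

At every stage $u$ is holomorphic at those points of $E$ where the central fibre is smooth, since its polar divisor lies in the other components. As $\bar u$ has a pole at every puncture, each puncture remains a node. Since $C$ is hyperbolic, $E$ is never contracted. Hence $C$ is a piece of the tail.
\end{proof}

\section{Pieces with one puncture}\label{sec:one}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $C=R\smallsetminus\{p\}$ be a spectral tower. Every puncture of $C_i$ is the image of $p$. So each $C_i$ has one puncture, and the maps $C_i\to C_{i-1}$ are finite. The injective immersions $C_i\to T^*C_{i-1}$ are therefore closed embeddings. If the canonical bundle of $C_{i-1}$ is trivial, it follows that $\cO(C_i)=\cO(C_{i-1})[Y]/(F_i)$ with $F_i$ monic. The canonical bundle of $C_i$ is then trivial by adjunction. By induction we obtain the required chain of rings. Conversely, given such a chain, adjunction shows that all the canonical bundles are trivial, and the chain is a spectral tower. The first statement now follows from Theorem \ref{thm:main}.

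Let $H_i$ be the semigroup of pole orders of $A_i$, so $H_0=\N$. Assume that $H_{i-1}$ is telescopic, and let $a=\deg F_i$. The map $C_i\to C_{i-1}$ is totally ramified at the puncture. Choose a uniformizer $\xi$ there such that $A_{i-1}\subset\C((\xi^a))$. Apply Lemma \ref{lem:AM} with $P=A_{i-1}$ and $P[y]=A_i$, and set $\beta_j=-o(g_j)$. Then $H_i=aH_{i-1}+\sum_j\N\beta_j$. The semigroups
$$H^{(j)}=\frac1{e_j}\bigl(aH_{i-1}+\N\beta_1+\dots+\N\beta_j\bigr)$$
run from $H_{i-1}$ to $H_i$, and $H^{(j)}=n_jH^{(j-1)}+\N\,\beta_j/e_j$. The integer $\beta_j/e_j$ is prime to $n_j$ by part (1) of the lemma, and it lies in $H^{(j-1)}$ by part (3). So $H_i$ is telescopic.

Conversely, suppose that $A_r$ has semigroup $H$, and let $\beta\in H$ be prime to $m\ge2$. Choose $h\in A_r$ with pole order $\beta$. After adding a constant, $h$ has simple zeros. Then $A_r[Y]/(Y^m-h)$ is smooth, has one puncture, and has semigroup $mH+\N\beta$. So every telescopic semigroup is obtained.
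\end{proof}

\begin{example}
For one puncture, condition (1) of Theorem \ref{thm:main} says that $(2g-2)p$ is a canonical divisor. If $g\le3$, the semigroup then has two generators, so $C$ is a plane curve and occurs as a piece. Thus a curve of genus $2$ occurs with one attaching point exactly when that point is a Weierstrass point.

For every $g\ge5$, condition (1) is not sufficient. There are pairs $(R,p)$ with $(2g-2)p$ canonical whose gaps are $1,\dots,g-1,2g-1$ \cite{B}. The integers $g,\dots,2g-2$ are minimal generators of this semigroup, and there are at least four of them. In a telescopic semigroup other than $\N$, all minimal generators but one have a common factor. So these pairs never occur.
\end{example}

\section{Plane embeddings of bounded degree}\label{sec:degree}

It is not known whether every compact bordered Riemann surface embeds holomorphically in $\C^2$ (see \cite{AF}). When it does, its interior embeds properly \cite{FW}. Equivalently, one asks whether every compact subset of every curve $C$ is embedded by some regular map $C\to\C^2$. We do not answer this question, but we can decide when it is possible with a bound on the degree.

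\begin{theorem}
A curve $C$ is a spectral tower if and only if there is an integer $d$ with the following property: every compact subset of $C$ has a neighbourhood which is embedded in $\C^2$ by two regular functions with poles of order at most $d$.
\end{theorem}

\begin{proof}
Let $V$ be the space of regular functions with poles of order at most $d$, and let $\Phi_t\in V^2$ depend holomorphically on $t$ near $0$. The module $I/I_\Phi$ then has a coherent analytic version on $C\times C\times(\C,0)$, with the same completions at the points of $C\times C\times\{0\}$. Its support $Z$ consists of the double points and the critical points of the maps $\Phi_t$. By Lemma \ref{lem:stable}, $\Phi$ is separating if and only if the closure of $Z\smallsetminus\{t=0\}$ does not meet $\{t=0\}$.

If $C$ is a spectral tower, there is a separating pair in $\cO(C)[t]$, and its coefficients have poles of order at most some $d$. By the above, $\Phi_t$ embeds a neighbourhood of any given compact set when $t\ne0$ is small.

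Conversely, assume that the property holds for $d$. Exhaust $C$ by a semialgebraic family of compact sets $Q_\epsilon$, with $\epsilon\to0$. The pairs $(\phi,\epsilon)$ such that $\phi\in V^2$ is injective and immersive on $Q_\epsilon$ form a semialgebraic set. So we can choose $\phi$ as a semialgebraic function of $\epsilon$. After substituting $\epsilon=t^m$ and multiplying by a power of $t$, it becomes a convergent power series $\Phi_t$.

If $\Phi$ were not separating, $Z$ would contain a holomorphic disc through a point $(a,b,0)$ on which $t$ is nonconstant. On this disc $t$ takes all small positive values. For these values $\Phi_t$ would have a double point or a critical point in a fixed compact set, contrary to its choice. So $\Phi$ is separating, and Proposition \ref{prop:formal} applies.
\end{proof}

\end{document}
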